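\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rO}{\mathrm{O}}
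\newcommand{\rU}{\mathrm{U}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\bo}{\overline{\omega}}
\newcommand{\bT}{\overline{\Theta}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\bl}{\overline{\lambda}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\subjclass[2020]{22E46, 22E47, 11F27}
\keywords{local theta lifts, full theta lifts, $L$-factors, discrete series, automatic continuity}

\begin{document}
\title{Irreducibility of full theta lifts of real classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,G')$ be an irreducible real reductive dual pair of type I, and let $\Theta(\rho)$ be the full theta lift of an irreducible genuine Harish-Chandra module $\rho$ of $G$. Loke and Ma showed that $\Theta(\rho)$ is irreducible for unitarizable $\rho$ in the stable range, apart from a known exception. We remove both hypotheses. Our first main result is that, whenever $G$ is the smaller member, $\Theta(\rho)$ is zero or irreducible unless an explicit $L$-factor of $\rho$ has a pole at one specified point. Our second main result is the converse in the stable range. Outside that range the converse is false. We also prove, for all type I pairs, that the full lift of a discrete series representation is zero or irreducible, and that the algebraic and smooth full lifts agree.
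\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $D$ be $\bR$, $\bC$ or $\bH$ with one of its usual involutions, and put $d=\dim_\bR D$. Let $V$ be an $\epsilon$-Hermitian space and $V'$ a $(-\epsilon)$-Hermitian space over $D$, of positive dimensions $n$ and $n'$. Their isometry groups $(G,G')$ form an irreducible dual pair of type I. The pair is in the \emph{stable range} if the Witt index of $V'$ is at least $n$. We use the same letter for a group and for its inverse image in the metaplectic group, and we consider genuine representations.

Let $\omega$ be the smooth oscillator representation and $\sY$ its Fock model, with respect to maximal compact subgroups $K\subset G$ and $K'\subset G'$. For an irreducible $(\fg,K)$-module $\rho$, the maximal $\rho$-isotypic quotient of $\sY$ is $\rho\otimes\Theta(\rho)$. By Howe \cite{Ho}, the \emph{full theta lift} $\Theta(\rho)$ has finite length and an infinitesimal character. If nonzero, it has a unique irreducible quotient $\theta(\rho)$.

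Theorem A of Loke and Ma \cite{LM} gives $\Theta(\rho)=\theta(\rho)$ for unitarizable $\rho$ in the stable range, with the exception of a one dimensional representation of a symplectic group. In this paper $\rho$ is arbitrary, and so is the Witt index of $V'$.

\subsection{}\label{S12}
Put $d_0=\dim_\bR\{b\in D:\bar b=-\epsilon b\}$ and
\[
\kappa=\tfrac d2(n'-n)+d-d_0 .
\]
We call $G$ the \emph{smaller member} if $\kappa>0$. This holds in the stable range. Exchanging $G$ and $G'$ replaces $\kappa$ by $d-\kappa$, so at least one member of every pair is smaller. Table \ref{T1} lists $\kappa$ and defines a number $s_\kappa$.

\begin{table}[htbp]
\centering
\begin{tabular}{cc|cc}
$G$ & $G'$ & $\kappa$ & $s_\kappa$\\ \hline
$\Sp(n,\bR)$ & $\rO(p,q)$ & $(n'-n)/2$ & $\kappa$\\
$\rO(p,q)$ & $\Sp(n',\bR)$ & $(n'-n)/2+1$ & $\kappa$\\
$\rU(p,q)$ & $\rU(p',q')$ & $n'-n+1$ & $\kappa/2$\\
$\Sp(p,q)$ & $\rO^*(2n')$ & $2(n'-n)+1$ & $(\kappa-1)/2$\\
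$\rO^*(2n)$ & $\Sp(p,q)$ & $2(n'-n)+3$ & $(\kappa-1)/2$\\
$\Sp(n,\bC)$ & $\rO(n',\bC)$ & $n'-n$ & $\kappa/2$\\
$\rO(n,\bC)$ & $\Sp(n',\bC)$ & $n'-n+2$ & $\kappa/2$
\end{tabular}
\medskip
\caption{Type I pairs. Here $n=\dim_DV$ and $n'=\dim_DV'$.}\label{T1}
\end{table}

For $a\in\GL_r(D)$ set $|a|=|\det_\bR a|^{1/d}$. If $\tau$ is irreducible, let $e(\tau)$ be the real number for which $\tau|\cdot|^{-e(\tau)}$ has unitary central character. By the Langlands classification, $\rho$ is the unique irreducible submodule of a normalized induced representation
\begin{equation}\label{eq:Lang}
\Ind_Q^G(\chi\tau\otimes\sigma),\qquad \tau=\tau_1\times\cdots\times\tau_k,\qquad e(\tau_1)\le\cdots\le e(\tau_k)<0 .
\end{equation}
Here $Q$ has Levi factor $\GL_r(D)\times G_0$, each $\tau_i$ is an essentially square integrable representation of some $\GL_{r_i}(D)$, and $\sigma$ is irreducible and tempered. The genuine unitary character $\chi$ depends on $V'$ and is specified in \eqref{eq:mixed}.

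\begin{definition}
We call $\tau_i$ \emph{critical} if its Godement--Jacquet $L$-factor $L(s,\tau_i)$ has a pole at $s_\kappa$. We call $\rho$ \emph{critical} if some $\tau_i$ is.
\end{definition}

With $\bN=\{0,1,2,\dots\}$, the condition reads as follows.
\begin{enumerate}
\item[(a)] Let $r_i=1$ and $\tau_i=\tau^0|\cdot|^s$, with $\tau^0$ trivial on $\bR_{>0}$. Let $m$ be the least degree in which $\tau^0$ occurs in the polynomial functions on the real vector space $D$. Then $\tau_i$ is critical if and only if $\kappa+s+m\in-2\bN$.
\item[(b)] Let $D=\bR$ and $r_i=2$. Then $\tau_i\subset\nu_1\times\nu_2$, where $\nu_j=\sgn^{\epsilon_j}|\cdot|^{s_j}$ and $s_1-s_2$ is a positive integer. It is critical if and only if $\kappa+s_1\in-\bN$.
\end{enumerate}
A critical $\tau_i$ has $e(\tau_i)\le-\kappa$. When $s_\kappa>0$, the definition says that the $\chi^{-1}$-twisted standard $L$-function of $\rho$ has a pole at $s_\kappa$, since its other factors are holomorphic for $\re s>0$.

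\begin{thmA}\label{TA}
Suppose that $G$ is the smaller member. If $\rho$ is not critical, then $\Theta(\rho)$ is zero or irreducible.
\end{thmA}

\begin{thmA}\label{TB}
Suppose that $(G,G')$ is in the stable range. Then $\Theta(\rho)$ is irreducible if and only if $\rho$ is not critical.
\end{thmA}

These are proved in Sections \ref{S61} and \ref{S72}.

Theorem \ref{TB} accounts for the exception in \cite{LM}. The one dimensional representation of $\Sp(n,\bR)$ has $\tau_1=|\cdot|^{-n/2}$, so it is critical for $G'=\rO(n,n)$. Likewise the trivial representation of $\Sp(n,\bC)$ is critical for $G'=\rO(2n,\bC)$. This second case should be added to the list $(\dagger)$ in the arXiv version of \cite{LM}.

One would like Theorem \ref{TB} to hold for all nonzero lifts from the smaller member. This is false, as we show in Section \ref{S73}. We do not determine which critical representations have irreducible lifts outside the stable range.

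Over $p$-adic fields, Chen and Zou \cite{CZ} prove irreducibility under a condition on the cuspidal support. For type II pairs, the link with poles of $L$-functions was found by Fang, Sun and Xue \cite{FSX}; see also \cite{CLLTZ}. Geng and Wu \cite{GW} recently proved that $\theta(\rho)$ has multiplicity one in $\Theta(\rho)$ over $\bR$. We use their result, and they have announced applications of it to irreducibility.

\subsection{}
Our next result concerns tempered representations.

\begin{thmA}\label{TC}
The full lift $\Theta(\rho)$ is zero or irreducible in each of the following cases.
\begin{enumerate}
\item[(i)] $\rho$ is tempered and $G$ is the smaller member.
\item[(ii)] $\rho$ is a discrete series representation and $(G,G')$ is arbitrary.
\end{enumerate}
\end{thmA}

The proof is in Section \ref{S62}. Part (i) fails for $\kappa=0$, by Section \ref{S74}. Part (ii) is the real counterpart of a problem of Mui\'c; see Hanzer \cite{Ha1,Ha2} for the $p$-adic theory. Particular full lifts for unitary groups are treated in \cite[Appendix A]{X}.

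\subsection{}
Let $\pi$ be a Casselman--Wallach representation of $G$, with contragredient $\pi^*$ and Harish-Chandra module $\pi_K$. Put
\[
\Theta(\pi)=(\sY\otimes\pi^*_K)_{\fg,K},\qquad \Theta^\infty(\pi)=\text{the Hausdorff $G$-coinvariants of }\omega\ho\pi^* .
\]
For irreducible $\pi$ the first space is the full lift \cite[Proposition 2.3]{LMT}. By right exactness it always has finite length. We write $\bo$ for the contragredient of $\omega$, and $\bT$ for lifts with respect to $\bo$. If $\pi$ is convergent in the sense of Section \ref{S23}, we have Li's integral \cite{Li}
\begin{equation}\label{eq:B}
B(\varphi\otimes v',\psi\otimes v)=\int_G\inn{g\varphi}{\psi}\inn{gv'}{v}\,dg
\end{equation}
on $(\omega\ho\pi^*)\times(\bo\ho\pi)$.

\begin{thmA}\label{TD}
Let $(G,G')$ be arbitrary.
\begin{enumerate}
\item[(i)] The natural map identifies $\Theta(\pi)$ with the Harish-Chandra module of $\Theta^\infty(\pi)$.
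\item[(ii)] If $\pi$ is convergent, then $B$ is a perfect pairing between $\Theta(\pi)$ and $\bT(\pi^*)$. If $\pi$ is also irreducible, then $\Theta(\pi)$ is zero or irreducible.
\end{enumerate}
\end{thmA}

This is proved in Section \ref{S3}. Bao and Sun \cite{BS} obtained the analogue of (i) for $\theta$, for non-quaternionic pairs. Geng and Xue \cite{GX} showed that the smooth coinvariants are already Hausdorff. The quotient by the radical of $B$ was studied by Li \cite{Li} and He \cite{He}. Part (ii) says that this quotient is the whole full lift.

Theorem \ref{TB} and \cite[Theorem D]{LM} at once give the following. The theta lift of a cycle is defined in \cite{LM}.

\begin{corA}
In the stable range, $\mathrm{AC}(\theta(\rho))=\theta(\mathrm{AC}(\rho^*))$ for every $\rho$ which is not critical.
\end{corA}

\subsection{}
We outline the method. Far in the stable range, the Stone--Weierstrass argument of \cite{LM} does not need unitarity. A scaling limit, in the spirit of Langlands' lemma on matrix coefficients, carries the conclusion down the Witt tower. This gives Theorem \ref{TD}.

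Applied to the doubled pair, Theorem \ref{TD} yields an inverse $\gamma$ of $B$ which is defined even when $B$ diverges. The construction is related to the use of doubling by Gan and Takeda \cite{GT}, to Przebinda's Cauchy Harish-Chandra integral \cite{Pz}, and to the bimodule of Mesland and \c{S}eng\"un \cite{MS}. We prove that $\gamma$ is injective by analytic continuation in the Langlands parameter. This step uses a form of the induction principle of Kudla \cite{Ku} and M\oe glin \cite{Mo}. The only obstruction is a pole of a Godement--Jacquet integral.

\section{Mixed models and matrix coefficients}

\subsection{}
From now on, representations are Casselman--Wallach unless stated otherwise. We use the globalization theorem \cite[Chapter 11]{Wa}, \cite{BK} in three forms.
\begin{itemize}
\item Maps of Harish-Chandra modules extend to the globalizations.
\item The topology of $\pi$ is defined by Sobolev norms for $K$.
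\item A continuous functional on $\pi$, composed with $\pi(f)$ for $f\in C_c^\infty(G)$, lies in $\pi^*$.
\end{itemize}
In particular the space $\Hom_G(\omega,\pi)$ of continuous maps is the dual of $\Theta^\infty(\pi)$. The group $G'$ acts on it by $g'\ell=\ell\circ g'^{-1}$. We call $\ell$ \emph{smooth} if it is a finite sum of elements $f\ell'$ with $f\in C_c^\infty(G')$.

The image of $\Theta(\pi)$ in $\Theta^\infty(\pi)$ is dense and admissible, so it consists of all $K'$-finite vectors. Hence $\Theta^\infty(\pi)$ is Casselman--Wallach, and Theorem \ref{TD}(i) is a statement of injectivity. Also, every $K'$-finite $\ell$ satisfies $\ell=f\ell$ for some $f$.

\begin{lemma}\label{L:irr}
Let $\rho$ be irreducible. If there is an injective $(\fg',K')$-map $\Theta(\rho)^*\to\bT(\rho^*)$, then $\Theta(\rho)$ is zero or irreducible.
\end{lemma}

\begin{proof}
Assume $\Theta(\rho)\ne0$. Let $\mu'$ be the $K'$-type paired in the joint harmonics with a $K$-type of lowest degree in $\rho$. By \cite[Theorems 1.3 and 3.1]{GW}, $\mu'$ occurs in $\theta(\rho)$, and with the same multiplicity as in $\Theta(\rho)$. The same theorems, applied to $\bo$ and $\rho^*$, show that $\mu'^*$ does not occur in the unique maximal submodule of $\bT(\rho^*)$. So the submodule $\theta(\rho)^*$ of $\Theta(\rho)^*$ maps onto $\bT(\rho^*)$. Injectivity forces $\theta(\rho)^*=\Theta(\rho)^*$.
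\end{proof}

\subsection{}\label{S22}
Write $V=Y\oplus V_0\oplus\bY$, where $Y$ and $\bY$ are dual isotropic subspaces of dimension $r$. Let $Q=(\GL(Y)\times G_0)U$ be the stabilizer of $Y$, and $\overline Q=(\GL(Y)\times G_0)\overline U$ that of $\bY$. On $\GL(Y)$ we have $\delta_Q^{1/2}=|\cdot|^{h_r}$ with $h_r=d(n-r-1)/2+d_0$. Put
\[
c=dn'/2-h_r=\kappa+d(r-1)/2 .
\]
Let $E$ be the oscillator representation for $(V_0,V')$. The mixed model \cite{Ku,Li} attached to $Y$ is the Schwartz space $\omega=\cS(\Hom(Y,V'),E)$, with
\begin{equation}\label{eq:mixed}
\begin{aligned}
(a\varphi)(x)&=\chi(a)|a|^{dn'/2}\varphi(xa), & (g_0\varphi)(x)&=g_0\varphi(x),\\
(u\varphi)(x)&=u_x\varphi(x), & (g'\varphi)(x)&=g'\varphi(g'^{-1}x).
\end{aligned}
\end{equation}
Here $u_x$ lies in the Heisenberg group of $\Hom(V_0,V')$. Let $m(x)$ be the pullback to $Y$ of the form on $V'$. The subgroup $U_1\subset U$ which fixes $Y^\perp$ pointwise is dual to the space of such forms, and it acts by $u_x=\exp(i\inn{u}{m(x)})$. If $m(x)=0$, then $u\mapsto u_x$ factors through $U/U_1=\Hom(V_0,Y)$ and is given by composition with $x$. The models attached to $Y$ and $\bY$ are related by the Fourier transform in $x$.

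Let $\Omega$ be the set of injective $x$, and $\cN=\{x\in\Omega:m(x)=0\}$. The map $m$ is a submersion on $\Omega$. By Witt's theorem $\cN$ is empty or a single $G'$-orbit. We give it the invariant measure $dx/dm$, again written $dx$. Under $x\mapsto xa$ it is multiplied by $|a|^\mu$, where $\mu=dn'-2d_0-d(r-1)$. Fourier inversion gives, with suitable Haar measure,
\begin{equation}\label{eq:U1}
\int_{U_1}\int_\Omega F(x)e^{i\inn{u}{m(x)}}\,dx\,du=\int_\cN F(x)\,dx\qquad(F\in C_c^\infty(\Omega)).
\end{equation}

Let $Y'\subset V'$ be isotropic of dimension $r$, and let $\omega_0$ be the oscillator representation for $(V_0,Y'^\perp/Y')$. This pair has the same $\kappa$. Exchanging the roles of the two spaces gives $E=\cS(\Hom(Y',V_0),\omega_0)$. Let $\ev:E\to\omega_0$ be evaluation at $0$. The subgroup $\Hom(V_0,Y')$ of the Heisenberg group acts by multiplication by characters. Hence every continuous map on $E$ which is invariant under this subgroup factors through $\ev$, and
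\begin{equation}\label{eq:ev}
\int_{\Hom(V_0,Y')}\inn{\xi}{h\xi'}\,dh=\mathrm{const}\cdot\inn{\ev\xi}{\ev\xi'}\qquad(\xi\in E,\ \xi'\in\overline E).
\end{equation}

\subsection{}\label{S23}
Let $t_1\ge t_2\ge\cdots\ge0$ be the Cartan coordinates of $g\in G$, and put $\Delta(g)=\exp(-\sum t_i)$. Let $\Xi$ be Harish-Chandra's spherical function. The letter $q$ will denote a continuous seminorm, which may vary. Taking $Y$ maximal in \eqref{eq:mixed} gives the first of the inequalities
\begin{equation}\label{eq:est}
|\inn{g\varphi}{\psi}|\le\Delta(g)^{dn'/2}q(\varphi)q(\psi),\qquad \Delta^{dn'/2}\le\Xi\,\Delta^\kappa .
\end{equation}
The second holds because $\Xi\ge\Delta^{h_1}$. If $\kappa>0$, then $\Xi^2\Delta^\kappa$ is integrable.

We call $\pi$ \emph{convergent} if $|\inn{gv'}{v}|\le w(g)q(v')q(v)$ for a $K$-biinvariant function $w$ such that $\Delta^{dn'/2}w$ is integrable. Then \eqref{eq:B} is continuous. Every $\pi$ is convergent for large $n'$, by moderate growth. For tempered unitary $\pi$ one may take $w=\Xi$ \cite{Su}, so these are convergent when $\kappa>0$.

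\section{Automatic continuity and the convergent range}\label{S3}

\subsection{}
We begin with a formal remark.

\begin{lemma}\label{L:formal}
Suppose that $\pi$ is convergent and that $B$ is perfect on $\Theta(\pi)\times\bT(\pi^*)$. Then $\Theta(\pi)\to\Theta^\infty(\pi)$ is injective. Every smooth $\ell\in\Hom_G(\omega,\pi)$ equals $B(\cdot,\Psi)$ for some $\Psi\in\bo\ho\pi$, whose class in $\bT^\infty(\pi^*)$ is unique.
\end{lemma}

\begin{proof}
Since $B$ is continuous, both algebraic lifts inject into the smooth ones. By the globalization theorem, $B$ identifies $\bT^\infty(\pi^*)$ with the contragredient of $\Theta^\infty(\pi)$.
\end{proof}

The next proof is the argument of \cite[Section 2]{LM}, written without inner products.

\begin{prop}\label{P:stable}
In the stable range, $B$ is perfect for every convergent $\pi$.
\end{prop}

\begin{proof}
Let $M\supset G$ be the centralizer of $K'$, with $\fm=\fm^{(2,0)}\oplus\fm^{(1,1)}\oplus\fm^{(0,2)}$. Let $\cH\subset\sY$ be the kernel of $\fm^{(0,2)}$. We recall three facts from \cite{Ho} and \cite[Section 2.1 and Appendix A]{LM}. The projection $\fp\to\fm^{(2,0)}$ is an isomorphism. The space $\cH$ generates $\sY$ under $\fg$. In the stable range, multiplication is an isomorphism $S(\fm^{(2,0)})\otimes\cH\to\sY$.

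Thus any element of $\Theta(\pi)$ is represented by some $u=\sum h_i\otimes v_i'\in(\cH\otimes\pi^*_K)^K$. Suppose that $u$ is in the left kernel of $B$. Fix $v\in\pi_K$ and put $A(g)=\sum\inn{gv_i'}{v}h_i$. This function takes values in a finite dimensional $\fm^{(1,1)}$-stable subspace of $\cH$. The function $gA(g)$ is right $K$-invariant, and its integral against every $\psi\in\overline\sY$ is zero.

For $X\in\fp_\bR$, the Harish-Chandra decomposition in $M$ gives
\[
\exp(X)h=\exp(z(X))\,k(X)h\qquad(h\in\cH).
\]
Here $k(X)$ lies in the complexified maximal compact subgroup of $M$, and $z(X)$ is the projection of $\tanh X$ to $\fm^{(2,0)}$. As $\tanh$ is odd, $\tanh X\in\fp_\bR$. So $z$ embeds $\fp_\bR$ as a bounded subset of a real form of $\fm^{(2,0)}$.

We now separate homogeneous components in $S(\fm^{(2,0)})\otimes\cH$. This shows that $k(X)A(\exp X)$ is integrable for the invariant measure on $G/K$, and that its integral against every polynomial in $z(X)$ vanishes. By the Stone--Weierstrass theorem, $A=0$. Evaluating at $g=1$ for all $v$ gives $u=0$. The right kernel is zero by symmetry, and both modules are admissible.
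\end{proof}

\subsection{}{\it Proof of Theorem \ref{TD}(i).}\label{S32}
Let $V''=V'\oplus(Z\oplus\overline Z)$, where $Z,\overline Z$ are dual isotropic spaces. Take $Z$ so large that $(G,G'')$ is in the stable range and $\pi$ is convergent for it. Double primes refer to this pair. Let $P=(\GL(Z)\times G')N$ be the stabilizer of $Z$, and use the model $\omega''=\cS(\Hom(Z,V),\omega)$.

Evaluation at $0$ is a $G$-map $\omega''\to\omega$ which sends $\sY''$ onto $\sY$. It is $N$-invariant and $G'$-equivariant, and $\GL(Z)$ acts through a character $\zeta$. Let $T$ be the globalization of $\Theta(\pi)$. Frobenius reciprocity gives a $(\fg'',K'')$-map from $\Theta''(\pi)$ to the representation induced, without normalization, from $\zeta\otimes T$.

By Proposition \ref{P:stable} and Lemma \ref{L:formal}, this map extends continuously to $\Theta''^\infty(\pi)$. Evaluating at the identity, we get a continuous invariant map $\omega''\ho\pi^*\to T$. Compose it with $u\mapsto\phi\otimes u$, where $\phi$ is the Gaussian on $\Hom(Z,V)$ with $\phi(0)=1$. The result is a continuous invariant map $\omega\ho\pi^*\to T$ which extends the projection $\sY\otimes\pi_K^*\to\Theta(\pi)$. So $\Theta(\pi)\to\Theta^\infty(\pi)$ is injective. \qed

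\subsection{}{\it Proof of Theorem \ref{TD}(ii).}
We keep the notation of Section \ref{S32}. Let $u\in\omega\ho\pi^*$ satisfy $B(u,\cdot)=0$, and let $\ell$ be a continuous invariant functional. We shall show that $\ell(u)=0$. By (i) and symmetry this makes $B$ perfect, and Lemma \ref{L:irr} then gives the last assertion.

Put $\ell''(\Phi)=\ell(\Phi(0))$ for $\Phi\in\cS(\Hom(Z,V),\omega\ho\pi^*)$. Let $F\in C_c^\infty(G'')$ be supported in the open cell $P\overline N$. By Proposition \ref{P:stable} and Lemma \ref{L:formal}, there is $\Psi$ with
\begin{equation}\label{eq:desc}
\int_{G''}F(h)\,\ell''(h\Phi)\,dh=B''(\Phi,\Psi)\qquad\text{for all }\Phi .
\end{equation}
Take $\Phi_t(y)=\phi(y/t)u$ and let $t\to\infty$. The right side is
\[
\int_G\int_{\Hom(Z,V)}\phi(g^{-1}y/t)\,\inn{gu}{\Psi(y)}\,dy\,dg .
\]
The integrand is bounded by $\Delta(g)^{dn'/2}w(g)q(u)q(\Psi(y))$, which is integrable. So the limit is $B(u,\int\Psi(y)\,dy)=0$.

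For the left side, let $a_t\in\GL(Z)$ be the scalar $t^{-1}$. Then $a_t\Phi_1=\zeta(a_t)\Phi_t$ and $\ell''\circ a_t=\zeta(a_t)\ell''$. For $p\in P$ we have $\ell''\circ(a_t^{-1}pa_t)=\ell''\circ p$. Hence, for $\bar n\in\overline N$,
\[
\ell''(p\bar n\Phi_t)=\ell''\bigl(p\,(a_t^{-1}\bar na_t)\Phi_1\bigr)\longrightarrow\ell''(p\Phi_1),
\]
uniformly on compact sets. So $F$ integrates to zero against the continuous function $p\bar n\mapsto\ell''(p\Phi_1)$. As $F$ is arbitrary, this function vanishes. Its value at the identity is $\ell(u)$. \qed

\section{An inverse to the matrix coefficient integral}

In this section $\kappa>0$.

\subsection{}
The group $G$ acts diagonally on $\bo\ho\omega$. We write elements of this space as absolutely convergent sums $\sum_j\psi_j\otimes\varphi_j$.

\begin{prop}\label{P:copair}
For $f\in C_c^\infty(G')$ there is $\Phi_f=\sum_j\psi_j\otimes\varphi_j\in\bo\ho\omega$ such that
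\begin{equation}\label{eq:copair}
\inn{\varphi}{\bo(f)\psi}=\sum_j\int_G\inn{g\varphi}{\psi_j}\inn{\varphi_j}{g\psi}\,dg\qquad(\varphi\in\omega,\ \psi\in\bo).
\end{equation}
Its class in the Hausdorff $G$-coinvariants is unique.
\end{prop}

\begin{proof}
Let $G^\square$ be the isometry group of $V'\oplus(-V')$. Then $\omega\ho\bo$ is the oscillator representation for $(G,G^\square)$, up to a character of the cover of $G$. The trivial representation is convergent for this pair, since $\Delta^{dn'}\le\Xi^2\Delta^{2\kappa}$.

Let $P^\square$ be the stabilizer of the diagonal copy of $V'$. In the model attached to this isotropic subspace, the pairing $\tr:\omega\ho\bo\to\bC$ is a multiple of evaluation at $0$. So it is an eigenfunctional for $P^\square$. The map $g'\mapsto P^\square(1,g')$ is an open embedding into $P^\square\backslash G^\square$. Therefore the left side of \eqref{eq:copair} equals $\tr(F\cdot(\varphi\otimes\psi))$ for some $F\in C_c^\infty(G^\square)$. It is thus a smooth $G$-invariant functional. Apply Theorem \ref{TD}(ii) and Lemma \ref{L:formal} to $(G,G^\square)$.
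\end{proof}

\subsection{}
Now let $\pi$ be any representation of $G$. For $\ell\in\Hom_G(\omega,\pi)$ put
\[
\Gamma_f(\ell)=\text{the class of }\sum_j\psi_j\otimes\ell(\varphi_j)\text{ in }\bT^\infty(\pi^*).
\]
This is natural in $\pi$. Let $\alpha$ be a compactly supported distribution on $G'$. The uniqueness in Proposition \ref{P:copair} gives
\begin{equation}\label{eq:bal}
\Gamma_{\alpha*f}(\ell)=\alpha\,\Gamma_f(\ell),\qquad \Gamma_{f*\alpha}(\ell)=\Gamma_f(\alpha\ell).
\end{equation}
By Theorem \ref{TD}(i), $\Theta(\pi)^*$ is the space of $K'$-finite elements of $\Hom_G(\omega,\pi)$.

\begin{lemma}\label{L:gamma}
There is a $(\fg',K')$-map $\gamma:\Theta(\pi)^*\to\bT(\pi^*)$ such that $\gamma(\ell)=\Gamma_f(\ell)$ whenever $f\ell=\ell$.
\end{lemma}

\begin{proof}
If $f\ell=\ell$, then \eqref{eq:bal} gives $f_1\Gamma_f(\ell)=\Gamma_{f_1}(\ell)$ for all $f_1\in C_c^\infty(G')$. These equations determine $\Gamma_f(\ell)$. So $\gamma$ is well defined and linear. For $\alpha$ in $\fg'$ or $K'$ we have $f_1\gamma(\alpha\ell)=\Gamma_{f_1*\alpha}(\ell)=f_1\alpha\gamma(\ell)$, so $\gamma$ is equivariant.
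\end{proof}

\begin{lemma}\label{L:inverse}
If $\pi$ is tempered and unitary, then $f\ell=B(\cdot,\Gamma_f(\ell))$ for all $\ell\in\Hom_G(\omega,\pi)$ and $f\in C_c^\infty(G')$.
\end{lemma}

\begin{proof}
By the Dixmier--Malliavin theorem, $f$ is a finite sum of convolutions. So \eqref{eq:bal} allows us to assume that $\ell$ is smooth. By Theorem \ref{TD}(ii) and Lemma \ref{L:formal}, $\ell$ is an absolutely convergent sum of functionals $B(\cdot,\psi\otimes v)$. For one such functional,
\[
B(\varphi\otimes v',\Gamma_f(\ell))=\sum_j\int_G\int_G\inn{g\varphi}{\psi_j}\inn{h\varphi_j}{\psi}\inn{hgv'}{v}\,dh\,dg .
\]
Up to seminorms, the integrand is bounded by $(\Xi\Delta^\kappa)(g)\,(\Xi\Delta^\kappa)(h)\,\Xi(hg)$. Since $\int_K\Xi(hkg)\,dk=\Xi(h)\Xi(g)$, this has integral $(\int\Xi^2\Delta^\kappa)^2<\infty$. Replace $h$ by $hg^{-1}$ and integrate over $g$ first. By \eqref{eq:copair} we obtain
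\[
\int_G\inn{h\varphi}{\bo(f)\psi}\inn{hv'}{v}\,dh=(f\ell)(\varphi\otimes v').\qedhere
\]
\end{proof}

\section{Maps to induced representations}\label{S5}

In this section $\kappa>0$ and $\pi=\Ind_Q^G(\chi\tau\otimes\sigma)$. Here $\sigma$ is irreducible, and $\tau=\tau_1\times\cdots\times\tau_k$ with each $\tau_i$ essentially square integrable and $e(\tau_i)\le0$. We put
\[
\tau_z=\tau_1|\cdot|^{z_1}\times\cdots\times\tau_k|\cdot|^{z_k},\qquad \pi_z=\Ind_Q^G(\chi\tau_z\otimes\sigma)\qquad(z\in\bC^k),
\]
realized on fixed spaces in the compact picture.

For $\ell\in\Hom_G(\omega,\pi)$ let $\lambda(\varphi)=\ell(\varphi)(1)$. By Frobenius reciprocity and \eqref{eq:mixed}, giving $\ell$ is the same as giving a continuous map $\lambda:\omega\to\tau\ho\sigma$ which is $U$-invariant, is $G_0$-equivariant, and satisfies
\begin{equation}\label{eq:equiv}
\lambda(\varphi(\cdot\,a))=|a|^{-c}\tau(a)\lambda(\varphi)\qquad(a\in\GL(Y)).
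\end{equation}

\subsection{}
We first show that the complement of $\Omega$ contributes nothing.

\begin{lemma}\label{L:boundary}
If $\lambda$ vanishes on $C_c^\infty(\Omega,E)$, then $\ell=0$.
\end{lemma}

\begin{proof}
Embed $\tau$ in a principal series $\nu_1\times\cdots\times\nu_r$, where the $\nu_i$ are irreducible representations of $D^\times$. We can arrange that
\begin{equation}\label{eq:nu}
\text{no $\nu_i|\cdot|^{-\kappa}$ occurs in the polynomial functions on any $D^N$.}
\end{equation}
Indeed, this is automatic when $e(\nu_i)\le0$. That covers the factors $\tau_j$ with $r_j=1$, and the second character of a factor with $r_j=2$. For the first character of such a factor we use \eqref{eq:signs} to choose the sign.

Fix $\xi\in E$ and a vector in $\sigma^*$. Pair $\lambda(\varphi\otimes\xi)$ with this vector and evaluate at $1\in\GL(Y)$. This gives a tempered distribution $\Lambda$ on $\Hom(Y,V')$ with values in $\nu_1\otimes\cdots\otimes\nu_r$. By \eqref{eq:equiv} it suffices to show that every such $\Lambda$ is zero.

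Write $x=(x_1,\dots,x_r)$. By \eqref{eq:equiv}, $\Lambda$ is invariant under adding to $x_i$ a combination of $x_1,\dots,x_{i-1}$. Under $x_i\mapsto x_it$ it transforms by $|t|^{-\kappa-d(i-1)}\nu_i(t)$.

Let $O_i$ be the open set where $x_1,\dots,x_{i-1}$ are independent. Let $\Sigma_i\subset O_i$ be the subset where $x_i$ lies in their span. If $\Lambda\ne0$, take the largest $i$ such that its support meets $\Sigma_i$. Then $\Lambda|_{O_i}$ is supported on $\Sigma_i$. On $O_i$ write $x_i=\sum_{j<i}x_jb_j+y$, with $y$ orthogonal to the span for an auxiliary positive form. Invariance in $b$ gives $\Lambda(\varphi)=\Lambda_1(\int\varphi\,db)$. The distribution $\Lambda_1$ has finite order and is supported on $y=0$, so it depends only on a Taylor polynomial in $y$. Under $y\mapsto yt$ it transforms by $|t|^{-\kappa}\nu_i(t)$. This contradicts \eqref{eq:nu}.
\end{proof}

\subsection{}
Let $\ell$ be smooth. Differentiating the $U_1$-invariance shows that $\lambda$ is killed by the coordinates of $m(x)$. Since $m$ is a submersion on $\Omega$, the restriction of $\lambda$ to $C_c^\infty(\Omega,E)$ is a distribution on $\cN$. As $G'$ is transitive on $\cN$ and $\ell$ is smooth, this distribution is a smooth function. That is,
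\begin{equation}\label{eq:eta}
\lambda(\varphi)=\int_\cN\eta_\ell(x)\varphi(x)\,dx\qquad(\varphi\in C_c^\infty(\Omega,E)),
\end{equation}
where $\eta_\ell(x):E\to\tau\ho\sigma$ is continuous and depends smoothly on $x$. The function $\eta_\ell$ is unique, and it determines $\ell$ by Lemma \ref{L:boundary}. By uniqueness, $\eta_\ell(x)$ is $G_0$-equivariant, and
\begin{equation}\label{eq:etaeq}
\begin{gathered}
\eta_\ell(x)u_x=\eta_\ell(x),\qquad \eta_\ell(xa)=|a|^{c-\mu}\tau(a)^{-1}\eta_\ell(x),\\
\eta_{g'\ell}(x)=\eta_\ell(g'^{-1}x)g'^{-1}.
\end{gathered}
\end{equation}

Let $\cD=\{z:\re z_i+e(\tau_i)<\kappa\text{ for all }i\}$. This domain contains $0$.

\begin{lemma}\label{L:deform}
Every smooth $\ell$ is the value at $z=0$ of a holomorphic family $\ell_z\in\Hom_G(\omega,\pi_z)$, $z\in\cD$.
\end{lemma}

\begin{proof}
Let $\cN_1\subset\cN$ be the compact set of isometric embeddings for auxiliary positive forms. In polar coordinates $x=x_1a$, the measure on $\cN$ is $|a|^\mu\,da\,dx_1$. Define
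\[
\lambda_z(\varphi)=\int_{\cN_1}\int_{\GL(Y)}|a|^c\,\tau_z(a)^{-1}\eta_\ell(x_1)\varphi(x_1a)\,da\,dx_1\qquad(\varphi\in\omega).
\]
The function $a\mapsto\varphi(x_1a)$ is Schwartz on $\End(Y)$. By Lemma \ref{L:GJ}(i), applied to $\tau^*$, the integral converges weakly for $z\in\cD$. The bounds are locally uniform in $z$.

A change of variable gives \eqref{eq:equiv} for $\tau_z$. In particular $\lambda_z$ commutes with the Casimir operator of the maximal compact subgroup of $\GL(Y)$. So the bounds hold in every Sobolev norm, and $\lambda_z$ is a holomorphic family of continuous maps into $\tau\ho\sigma$. It is $G_0$-equivariant. It is $U$-invariant by \eqref{eq:etaeq}, because $x_1a$ and $x_1$ have the same image. Thus it defines $\ell_z$.

By \eqref{eq:eta} and \eqref{eq:etaeq}, $\lambda_0$ agrees with $\lambda$ on $C_c^\infty(\Omega,E)$. Lemma \ref{L:boundary} gives $\ell_0=\ell$.
\end{proof}

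\begin{lemma}\label{L:exponent}
Let $x_0\in\cN$ have image $Y'$, and let $Q'\subset G'$ be the stabilizer of $Y'$. The map $\ell\mapsto\eta_\ell(x_0)$ is invariant under the unipotent radical of $Q'$. A positive scalar $t\in\GL(Y')$ acts through $\delta_{Q'}^{1/2}(t)\tau(t)$.
\end{lemma}

\begin{proof}
By \eqref{eq:etaeq}, $\eta_\ell(x_0)$ factors through $\ev$. The unipotent radical fixes both $x_0$ and $\ev$. Next, $\ev\circ t^{-1}=t^{-rd(n-2r)/2}\ev$ and $t^{-1}x_0=x_0t^{-1}$. So \eqref{eq:etaeq} gives $\eta_{t\ell}(x_0)=t^{rh}\tau(t)\eta_\ell(x_0)$, where
\[
h=\mu-c-d(n-2r)/2=d(n'-r-1)/2+d-d_0 .
\]
This is the number $h_r$ for $G'$.
\end{proof}

\subsection{}
Assume now that $\sigma$ is tempered. Let $\cD_u=\{z:\re z_i=-e(\tau_i)\text{ for all }i\}\subset\cD$. For $z\in\cD_u$, $\pi_z$ is tempered and unitary.

Fix $\varphi\in C_c^\infty(\Omega,E)$ and a pure tensor $w'\in\tau^*\otimes\sigma^*$. Put $L=\GL(Y)\times G_0$. For $\psi\in\bo$ and $w\in\tau\ho\sigma$, consider the iterated integral
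\begin{equation}\label{eq:lbar}
\inn{w}{\bl_z(\psi)}=\int_L\int_U\inn{\varphi}{ul\psi}\,\delta_Q^{-1/2}(l)\,\inn{(\chi\tau_z\otimes\sigma)(l)w}{w'}\,du\,dl .
\end{equation}

\begin{lemma}\label{L:lbar}
The integral \eqref{eq:lbar} converges near $\cD_u$. It extends to a meromorphic family of continuous bilinear forms on $\bC^k$, with poles along a locally finite family of hyperplanes. If no $\tau_i$ is critical, then it is holomorphic at $z=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:U1} and \eqref{eq:ev},
\[
\int_U\inn{\varphi}{u\psi}\,du=\int_\cN\inn{\varphi(x)}{\psi(x)}_x\,dx .
\]
Here $\inn{\cdot}{\cdot}_x$ is a multiple of the pairing on $\omega_0$, pulled back by the map $\ev$ attached to the image of $x$. Only a compact set of $x$ is involved. By \eqref{eq:mixed}, the right side of \eqref{eq:lbar} becomes
\[
\int_\cN\int_{\GL(Y)}\int_{G_0}\inn{\varphi(x)}{g_0\psi(xa)}_x\,\inn{(\tau_z(a)\otimes\sigma(g_0))w}{w'}\,|a|^c\,dg_0\,da\,dx .
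\]
The integral over $G_0$ converges by \eqref{eq:est} for $\omega_0$, since $\sigma$ is tempered and $\kappa>0$. It is continuous in $\psi(xa)$, which is a Schwartz function of $a\in\End(Y)$. What remains is a compactly supported integral of Godement--Jacquet integrals, to which Lemma \ref{L:GJ}(i) and (ii) apply.
\end{proof}

A change of variable shows that $\bl_z$ is $Q$-equivariant, with values in the dual of $\chi\tau_z\otimes\sigma$ twisted by $\delta_Q^{1/2}$. Hence, away from the poles,
\[
M_z(\psi\otimes F)=\int_K\inn{F(k)}{\bl_z(k\psi)}\,dk
\]
is a continuous $G$-invariant functional on $\bo\ho\pi_z$.

\section{Irreducibility of the full lift}

\subsection{}{\it Proof of Theorem \ref{TA}.}\label{S61}
If $\rho$ is tempered, then it is convergent and Theorem \ref{TD}(ii) applies. Otherwise embed $\rho$ in the representation $\pi$ of \eqref{eq:Lang}. By Lemma \ref{L:irr}, it is enough to prove that $\gamma$ is injective on $\Theta(\rho)^*$.

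Let $\ell\ne0$ be a $K'$-finite element of $\Hom_G(\omega,\rho)\subset\Hom_G(\omega,\pi)$. Choose $f$ with $f\ell=\ell$. By Lemma \ref{L:boundary} there are $\varphi\in C_c^\infty(\Omega,E)$ and a pure tensor $w'$ such that $\inn{\ell(\varphi)(1)}{w'}\ne0$. Form $\ell_z$ as in Lemma \ref{L:deform}, and form $M_z$ from $\varphi$ and $w'$. We claim that
\begin{equation}\label{eq:key}
\inn{(f\ell_z)(\varphi)(1)}{w'}=M_z(\Gamma_f(\ell_z))
\end{equation}
as meromorphic functions on $\cD$.

First let $z\in\cD_u$. By Lemma \ref{L:inverse}, we have weakly in $\pi_z$
\[
(f\ell_z)(\varphi)=\sum_j\int_G\inn{\varphi}{g\psi_j}\;g\,\ell_z(\varphi_j)\,dg .
\]
We may evaluate this identity at points of $K$. Indeed, for $F\in\pi_z$ the temperedness of $\tau_z\otimes\sigma$ gives
\[
|\inn{F(ulk)}{w'}|\le q(F)\,\delta_Q^{1/2}(l)\,\Xi_L(l).
\]
The average of the right side over left translations by $K$ is $q(F)\Xi$. Together with \eqref{eq:est}, this bounds the integral evaluated at $k\in K$ by a multiple of $\int\Xi^2\Delta^\kappa$. Moving $k$ onto $\varphi$ shows that the value is continuous in $k$. Thus
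\[
\inn{(f\ell_z)(\varphi)(1)}{w'}=\sum_j\int_G\inn{\varphi}{g\psi_j}\inn{\ell_z(\varphi_j)(g)}{w'}\,dg .
\]
Write $g=ulk$, so that $dg=\delta_Q^{-1}(l)\,du\,dl\,dk$. By \eqref{eq:lbar}, the right side equals $\sum_jM_z(\psi_j\otimes\ell_z(\varphi_j))$. This is \eqref{eq:key} on $\cD_u$.

The vector $\Phi_f$ does not depend on $z$. So by Lemmas \ref{L:deform} and \ref{L:lbar}, both sides of \eqref{eq:key} are meromorphic on the convex domain $\cD$. They agree on the maximal totally real subspace $\cD_u$, and the claim follows.

Since $\rho$ is not critical, $M_z$ is holomorphic at $0$. At that point the left side of \eqref{eq:key} is nonzero. Hence $\Gamma_f(\ell)\ne0$ in $\bT^\infty(\pi^*)$. By naturality this class is the image of $\gamma(\ell)\in\bT(\rho^*)$. Therefore $\gamma(\ell)\ne0$. \qed

\subsection{}{\it Proof of Theorem \ref{TC}.}\label{S62}
Part (i) is a special case of Theorem \ref{TA}. For (ii) we may therefore assume $\kappa\le0$. Then $G'$ is the smaller member, and Section \ref{S5} applies with the two groups exchanged. Put $T=\Theta^\infty(\rho)$.

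By an exponent we mean the real part $(\beta_1,\beta_2,\dots)$ of a normalized weight of the split torus on $H_0(\mathfrak n,\cdot)$. Here $\mathfrak n$ is the nilradical attached to a maximal isotropic flag. Casselman's criterion \cite{CM,HS} says that a module of finite length has square integrable matrix coefficients if and only if $\beta_1+\cdots+\beta_r>0$ for all exponents and all $r$. If $T$ has this property, then it is unitarizable and hence semisimple. By Howe's theorem and Theorem \ref{TD}(i) we are then done.

Suppose not. Choose an exponent of $T$ and an index $r$ for which $e=(\beta_1+\cdots+\beta_r)/r$ is least, and among these take $r$ least. Then $e\le0$. Let $Q'\subset G'$ be the stabilizer of an isotropic subspace of dimension $r$. The normalized zeroth homology of $T$ along $Q'$ has an irreducible quotient $\chi'\tau\otimes\sigma'$ with $e(\tau)=e$. Its exponents are exponents of $T$. By the choice of $r$, the mean of the first $j<r$ coordinates of each of them exceeds $e$. Casselman's criterion for $\GL_r(D)$ shows that $\tau$ is essentially square integrable.

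Frobenius reciprocity gives a nonzero map $T\to\pi'=\Ind_{Q'}^{G'}(\chi'\tau\otimes\sigma')$. Composing with $\omega\ho\rho^*\to T$, we obtain a nonzero $G$-map
\[
\rho^*\to\Hom_{G'}(\omega,\pi'),\qquad v\mapsto\ell_v .
\]
Each $\ell_v$ is smooth, by the Dixmier--Malliavin theorem. By Lemma \ref{L:boundary}, the corresponding set $\cN$ is nonempty, and since $G$ is transitive on it, the map $v\mapsto\eta_{\ell_v}(x_0)$ is nonzero. It is continuous by the closed graph theorem. Lemma \ref{L:exponent} now shows that $\rho^*$ has an exponent whose first $r$ coordinates add up to $re\le0$. This is impossible for a discrete series representation. \qed

\section{Critical representations}

\subsection{}
Assume that $(G,G')$ is in the stable range. Fix an isotropic $Z\subset V'$ of dimension $n$, and write the model attached to it as $\omega=\cS(\Hom(Z,V),E')$. Let $\omega^\circ$ be the $G$-stable subspace of functions with compact support in the set of isomorphisms $Z\to V$.

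\begin{lemma}\label{L:circ}
\begin{enumerate}
\item[(i)] For every $\pi\ne0$, the image of $\omega^\circ\otimes\pi^*$ in $\Theta^\infty(\pi)$ is nonzero.
\item[(ii)] Let $\varphi\in\omega^\circ$. In the model attached to an isotropic subspace $\bY\subset V$, the function $\varphi$ vanishes near the non-injective elements of $\Hom(\bY,V')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix an isomorphism $y_0:Z\to V$, a vector $\xi'\in\overline{E'}$ and $v\in\pi$. The integral
\[
\int_G\inn{g\varphi(g^{-1}y_0)}{\xi'}\inn{gv'}{v}\,dg
\]
converges for all $\varphi\in\omega$ and $v'\in\pi^*$, because $\|g^{-1}y_0\|$ is comparable to $\|g\|$. It defines a continuous invariant functional. The orbit $Gy_0$ is closed and free, so the functional is nonzero for suitable $\varphi$ concentrated near $y_0$.

(ii) The isotropic subspace $A=\bY\otimes Z$ of the symplectic space acts in both models by multiplication by characters. Its dual $\widehat A$ is the space of pairings between $\bY$ and $Z$. An isomorphism $Z\to V$ gives a pairing with no kernel in $\bY$. A non-injective map $\bY\to V'$ gives a pairing with a kernel in $\bY$.

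Choose $F\in C_c^\infty(\widehat A)$, supported on pairings of the first kind, with $F=1$ on the image of the support of $\varphi$. The operator $\int_A\widehat F(a)\omega(a)\,da$ fixes $\varphi$. In either model it is multiplication by the pullback of $F$.
\end{proof}

\subsection{}{\it Proof of Theorem \ref{TB}.}\label{S72}
By Lemma \ref{L:circ}(i), $\Theta(\rho)\ne0$. So Theorem \ref{TA} gives one implication.

Suppose that $\rho$ is critical. We shall construct a nonzero $\ell\in\Hom_G(\omega,\rho)$ such that every $g'\ell$ vanishes on $\omega^\circ$. The common kernel of the $g'\ell$ is then a proper closed submodule of $\Theta^\infty(\rho)$. It is nonzero by Lemma \ref{L:circ}(i), so $\Theta(\rho)$ is reducible.

We regroup the data in \eqref{eq:Lang}. Let $\tau_1,\dots,\tau_m$ be the factors with $e(\tau_i)\le-\kappa$. They include all the critical ones. From now on, $\tau$ is the Langlands submodule of $\tau_1\times\cdots\times\tau_m$, a representation of $\GL(Y)$, and $\sigma$ is the irreducible representation of $G_0$ with the remaining Langlands data. The standard intertwining integral
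\[
J:\Ind_{\overline Q}^G(\chi\tau\otimes\sigma)\to\Ind_Q^G(\chi\tau\otimes\sigma),\qquad JF(g)=\int_UF(ug)\,du,
\]
converges absolutely. Its image is $\rho$, by the factorization of the long intertwining operator.

Choose dual isotropic subspaces $Y',\bY'\subset V'$ of dimension $r=\dim Y$, and an isomorphism $x_1:Y\to\bY'$. We use $x_1$ to identify $V'/Y'^\perp$ with $Y$. Each $x\in\Hom(Y,V')$ then has an image $\bar x\in\End(Y)$. The pair attached to $\omega_0$ is again in the stable range, so Lemma \ref{L:circ}(i) provides a nonzero $G_0$-map $\ell_0:\omega_0\to\sigma$. Fix $w\ne0$ in $\tau$. In the model attached to $Y$, put
\begin{equation}\label{eq:plus}
\lambda^+(\varphi)=\int_{\Hom(Y,V')}|\bar x|^{-c}\,\tau(\bar x)^{-1}w\otimes\ell_0(\ev\varphi(x))\,dx .
\end{equation}
This converges weakly by Lemma \ref{L:GJ}(iii). It is $G_0$-equivariant, and \eqref{eq:mixed} gives
\[
\lambda^+(a\varphi)=\chi(a)|a|^{-h_r}\tau(a)\lambda^+(\varphi).
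\]

Now pass to the model attached to $\bY$. The Fourier transform turns integration along $\Hom(Y,Y'^\perp)$ into restriction to $\Hom(\bY,Y')$. So $\lambda^+(\varphi)$ is obtained by restricting $\ell_0\circ\ev\circ\varphi$ to $\Hom(\bY,Y')$ and applying the Fourier transform of $|y|^{-c}\tau(y)^{-1}w$. This has two consequences.

First, $\lambda^+$ is $\overline U$-invariant. It therefore defines a $G$-map $\ell^+:\omega\to\Ind_{\overline Q}^G(\chi\tau\otimes\sigma)$.

Second, by Lemma \ref{L:GJ}(iii), $\lambda^+$ kills every function which vanishes near the non-injective elements of $\Hom(\bY,V')$. This class of functions is $G'$-stable. It contains the $G$-stable space $\omega^\circ$, by Lemma \ref{L:circ}(ii). Hence every $g'\ell^+$ vanishes on $\omega^\circ$.

It remains to see that $\ell=J\circ\ell^+$ is nonzero. Return to the model attached to $Y$. Take $\varphi=\phi\otimes\xi$, where $\xi\in E$ and $\phi\ge0$ is a bump function at $x_1\in\cN$. By \eqref{eq:U1} and \eqref{eq:plus},
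\[
\ell(\varphi)(1)=\int_\cN\phi(x)\,|\bar x|^{-c}\tau(\bar x)^{-1}w\otimes\ell_0\Bigl(\int_{U/U_1}\ev(u_x\xi)\,du\Bigr)dx .
\]
For $x$ near $x_1$, the image of $x$ is transverse to $Y'^\perp$. The operators $u_x$ therefore translate $\Hom(Y',V_0)$ simply transitively. So the inner integral converges and is continuous in $x$. At $x_1$ it is a nonzero multiple of $\int\xi(y)\,dy$, which can be any vector of $\omega_0$. Choose $\xi$ so that $\ell_0$ does not kill this vector, and take the support of $\phi$ small. Then $\ell(\varphi)\ne0$. \qed

\subsection{}\label{S73}
We show that a critical representation of the smaller member can have an irreducible lift. Let $(G,G')=(\rO(3,\bC),\SL(2,\bC))$, so that $\kappa=1$. The covers split canonically and $\chi$ is trivial. The trivial representation $\rho$ has $\tau_1=|\cdot|^{-1}$, so it is critical.

In the model $\omega=\cS(V)$, evaluation at $0$ gives a nonzero map from $\Theta(\rho)$ to the principal series of $\SL(2,\bC)$ attached to $|a|=a^{1/2}\bar a^{1/2}$. This principal series is irreducible, so it is $\theta(\rho)$. The only other irreducible module with the same infinitesimal character is the principal series attached to $a^{1/2}\bar a^{-1/2}$, on which $-1$ acts nontrivially. But $-1\in G'$ acts on $\omega$ as $-1\in G$ does, and hence trivially on $\Theta(\rho)$. So all constituents of $\Theta(\rho)$ are isomorphic to $\theta(\rho)$. By multiplicity one \cite[Theorem 1.2]{GW}, $\Theta(\rho)$ is irreducible.

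\subsection{}\label{S74}
We show that Theorem \ref{TC}(i) needs $\kappa>0$. Let $(G,G')=(\SL(2,\bR),\rO(1,1))$, so that $\kappa=0$ and $\omega=\cS(\bR^2)$. Let $I(s)$ be the spherical principal series of $G$. The Mellin transform along lines gives nonzero maps $\ell_s:\omega\to I(s)$, holomorphic near $s=0$. With a suitable choice of coordinate, $t\in\bR_{>0}\subset G'$ acts on $\ell_s$ by $t^s$.

Let $R_s:I(-s)\to I(s)$ be the normalized intertwining operator, with $R_0=1$. The family $\ell_s-R_s\ell_{-s}$ vanishes at $s=0$, so its derivative $\ell'$ there is a $G$-map $\omega\to I(0)$. We have $t\ell'=\ell'+2(\log t)\ell_0$. Thus $\bR_{>0}$ does not act semisimply on $\Theta(I(0))$. The irreducible tempered representation $I(0)$ therefore has a reducible full lift.

\appendix

\section{Godement--Jacquet integrals}

We collect the facts from \cite{GJ,Ja} used above, with the uniformity in parameters that we need. Let $\tau_1,\dots,\tau_k$ be essentially square integrable, with no condition on the $e(\tau_i)$, and define $\tau_z$ as in Section \ref{S5}. For $\Phi\in\cS(\End(Y))$, $w\in\tau$ and $w'\in\tau^*$, put
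\[
Z(z)=\int_{\GL(Y)}\Phi(a)\inn{\tau_z(a)w}{w'}\,|a|^{\kappa+d(r-1)/2}\,da .
\]
This is the Godement--Jacquet integral at $s=s_\kappa$. Replacing $\kappa$ by $d-\kappa$ replaces $s_\kappa$ by $1-s_\kappa$.

We also recall that an essentially square integrable representation of $\GL_2(\bR)$ embeds in both of
\begin{equation}\label{eq:signs}
\nu_1\times\nu_2\quad\text{and}\quad\nu_1\sgn\times\,\nu_2\sgn,\qquad\text{where }e(\nu_1)>e(\nu_2).
\end{equation}

\begin{lemma}\label{L:GJ}
\begin{enumerate}
\item[(i)] Suppose $\kappa+\re z_i+e(\tau_i)>0$ for all $i$. Then $Z(z)$ converges absolutely and is continuous in $(\Phi,w,w')$, locally uniformly in $z$.
\item[(ii)] The integral $Z$ extends to a meromorphic family of continuous trilinear forms. Its poles lie on a locally finite family of hyperplanes $z_i=\mathrm{const}$. If no $\tau_i$ is critical, then it is holomorphic at $0$.
\item[(iii)] Suppose that $e(\tau_i)\le-\kappa$ for all $i$ and that some $\tau_i$ is critical. Let $w$ lie in an irreducible submodule of $\tau$. Then $|y|^{-c}\tau(y)^{-1}w$ is weakly integrable against Schwartz functions on $\End(Y)$. Its Fourier transform is supported on the singular matrices.
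\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $a_1\ge\cdots\ge a_r$ be the singular values of $a$. Let $\varepsilon_1,\dots,\varepsilon_r$ list the numbers $\re z_i+e(\tau_i)$, with multiplicities $r_i$. Up to seminorms, the matrix coefficient is bounded by the spherical function with parameter $\varepsilon$. It is therefore bounded by $\Xi(a)\max_p\prod_ja_j^{\varepsilon_{p(j)}}$, where $p$ runs over permutations. The product of $\Xi$ with the Haar density is at most $\prod_ja_j^{d(r+1-2j)/2}$, up to logarithmic factors. So each $a_j$ appears with exponent at least $\kappa+\min\varepsilon>0$.

(ii) Embed $\tau$ in a principal series $\nu_1\times\cdots\times\nu_r$, and lift $w'$ to its contragredient. Use the Iwasawa decomposition and integrate $\Phi$ over the strictly upper triangular matrices. This expresses $Z(z)$ as an integral, over a compact set, of multiple Tate integrals
\[
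\int_{(D^\times)^r}\Phi_1(t_1,\dots,t_r)\bigotimes_j\nu_j(t_j)|t_j|^{\kappa+z_{i(j)}}\,d^\times t .
\]
Here $\nu_j$ comes from $\tau_{i(j)}$, and $\Phi_1\in\cS(D^r)$ depends continuously on $\Phi$. Taylor expansion gives the meromorphic continuation. A pole passes through $0$ only if some $\nu_j$ satisfies condition (a) of Section \ref{S12}.

Suppose no $\tau_i$ is critical, and consider a factor with $r_i=2$. By condition (b), its first character is not critical for either choice in \eqref{eq:signs}. Its second character is critical for at most one choice. So the embedding can be chosen with no critical $\nu_j$.

(iii) We have $|y|^{-c}\,dy=|y|^{(d-\kappa)+d(r-1)/2}\,d^\times y$. Convergence follows from (i), applied to $\tau^*$ and $d-\kappa$. For a matrix coefficient $F$ of the submodule, put $\check F(y)=F(y^{-1})$. The functional equation \cite{GJ,Ja} is
\[
Z(\widehat\Phi,1-s,\check F)=\prod_i\frac{\varepsilon(s,\tau_i)\,L(1-s,\tau_i^*)}{L(s,\tau_i)}\cdot Z(\Phi,s,F).
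\]
At $s=s_\kappa$ the numerators are finite, because $d-\kappa+e(\tau_i^*)>0$. One denominator has a pole, so the product vanishes. If $\Phi$ has compact support in the invertible matrices, then $Z(\Phi,s,F)$ is entire. Hence the left side vanishes at $s_\kappa$.
\end{proof}

\end{document}
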